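\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Berry-Esseen bounds of order $n^{-d/2}$ for Hoeffding decompositions of order $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the distribution function of a degenerate $U$-statistic of order $d$ has an asymptotic expansion with remainder $O(n^{-d/2})$, provided that the kernel has $3d$ moments and sufficiently large partition rank. No Cram\'er condition or other smoothness is assumed, and the rate is optimal. This extends to every order the Berry-Esseen theorem ($d=1$) and the Bentkus-G\"otze theorem ($d=2$). A bound of the same order holds for non-symmetric Hoeffding decompositions whose components $W_J$ have size $O(n^{-|J|/2})$, with constants that remain bounded in the Gaussian regime of de Jong's theorem. For non-lattice kernels we obtain a remainder $o(n^{-d/2})$ and a local limit theorem. We give applications to weighted $U$-statistics, to quadratic forms, and to the values of real polynomials at integer points.
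\end{abstract}

\section{Introduction}

Stein's method has led to a general quantitative theory for functionals
$$
W=\sum_{J\subset\{1,\dots,n\},\ |J|\le d}W_J
$$
of $n$ independent random variables, written in Hoeffding form. The central limit theorem of de Jong (1990) for degenerate $U$-statistics was quantified in the Wasserstein distance by D\"obler and Peccati (2017), and in the Kolmogorov distance $d_K$ by D\"obler (2024). Privault and Serafin (2020) obtained Kolmogorov bounds for general Hoeffding decompositions, and applied them to weighted $U$-statistics and quadratic forms. None of these bounds can be of smaller order than $n^{-1/2}$. For non-Gaussian limits, general invariance principles give rates of the form $n^{-c/d}$, see Mossel et al.\ (2010) and Huang et al.\ (2024).

\medskip

For sums, the order $n^{-1/2}$ is forced by the atoms of lattice distributions. For a degenerate statistic of order $d$, the lattice obstruction only has size $n^{-d/2}$. One is thus led to ask whether $n^{-d/2}$ is the true accuracy of approximation by smooth distribution functions. When $d=2$, G\"otze (1979) obtained expansions with remainder $O(n^{-1+\varepsilon})$, and Bentkus and G\"otze (1999a) reached the optimal order $O(n^{-1})$ for kernels with at least nine non-zero eigenvalues. See Bentkus and G\"otze (1997) and G\"otze and Zaitsev (2014) for quadratic forms in sums of random vectors. To our knowledge, the optimal order had not been reached for any $d\geq3$. The related problem of bounding atoms is studied in Littlewood-Offord theory, see Grebennikov (2026) for the general bound $O(n^{-1/2})$, and Kwan et al.\ (2023) and Jin et al.\ (2025) for improvements under structural assumptions.

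\medskip

This paper answers the question for every $d$. The general result is Theorem~\ref{main}. It assumes that $\|W_J\|_{3d}=O(n^{-|J|/2})$ and that the component of order $d$ satisfies a non-degeneracy condition. It then approximates $\P(W\le x)$ within $O(n^{-d/2})$ by the distribution function of the Gaussian counterpart of $W$ and $d-1$ smooth corrections. The variables need not be identically distributed. The non-degeneracy condition holds automatically in the setting of de Jong's theorem, that is, when $W$ is degenerate and normalized and $\E[W^4]$ is close to $3$.

\medskip

For an i.i.d.\ sample and fixed symmetric degenerate kernels $h_1,\dots,h_d$, consider
\begin{equation}\label{Wn}
W_n=\sum_{j=1}^d n^{-j/2}\sum_{1\le i_1<\dots<i_j\le n}h_j(X_{i_1},\dots,X_{i_j}).
\end{equation}
Theorem~\ref{sym} states that
\begin{equation}\label{intro}
\sup_{x\in\R}\Big|\P(W_n\le x)-\sum_{j=0}^{d-1}n^{-j/2}F_j(x)\Big|=O(n^{-d/2}),
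\end{equation}
where the $F_j$ are continuously differentiable and do not depend on $n$. Apart from $3d$ moments, the only assumption is that the partition rank of $h_d$ exceeds a constant depending on $d$. For $d=2$ this rank is the number of non-zero eigenvalues. The rate in \eqref{intro} cannot be improved, and the rank assumption cannot be dropped. For non-lattice kernels, Theorem~\ref{nonlattice} gives the remainder $o(n^{-d/2})$ and a local limit theorem on intervals of length $n^{-d/2}$. These correspond to the theorems of Esseen (1945) and Stone (1965) for sums.

\medskip

The results also improve the normal approximation bounds quoted above. Take for example a normalized quadratic form $Q_n=\sum_{i\ne j}a_{ij}X_iX_j$ with $|a_{ij}|=O(1/n)$, $\E[X_i^3]=0$ and bounded fourth moments. Corollary~7.1 of Privault and Serafin (2020) bounds its distance to a standard normal variable $\mathcal N$ by $C\sqrt{\Tr(A^4)}$, where $A=(a_{ij})$. Corollary~\ref{quad} gives
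$$
d_K(Q_n,\mathcal N)\le C\big(|\Tr(A^3)|+\Tr(A^4)\big),
$$
which can be of order $1/n$, even for Rademacher variables. In another direction, Corollary~\ref{forms} derives from the local limit theorem analogues of the Oppenheim and Davenport-Lewis conjectures for non-singular real forms of any degree in sufficiently many variables.

\medskip

The overall strategy is that of Bentkus and G\"otze (1997, 1999a). From them we take the use of a multiplicative inequality for characteristic functions, its integration over level sets, and the reduction to random walks on a lattice. Symmetrization and splitting of the sample go back to G\"otze (1979), and the expansions follow Bergstr\"om (1951) and G\"otze (1985). A multiplicative inequality for Weyl sums of higher degree was found by Rydin Myerson (2018). It relies on translations of $\Z^s$, which are not available on a general sample space. We Poissonize the symmetrized statistic instead. The inequality then takes the exact form $\psi_m(\alpha)\psi_m(\alpha')\le\psi_{m/2}(\alpha-\alpha')$ for every measurable kernel of every order. This is an analogue of the subadditivity of analytic rank over finite fields, proved by Lovett (2019). We have not optimized the rank and moment assumptions, and for fixed kernels of order two those of Bentkus and G\"otze (1999a) are weaker than ours.

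\medskip

Section~\ref{s2} fixes the notation, and Section~\ref{s3} proves the multiplicative inequality. The general bound is derived in Section~\ref{s4}, and criteria for non-degeneracy are given in Section~\ref{s5}. Section~\ref{s6} treats symmetric and weighted $U$-statistics, and Section~\ref{s7} treats quadratic and higher degree forms.

\section{Preliminaries and notation}\label{s2}

We fix $d\ge2$ and put $[n]=\{1,\dots,n\}$,
$$
K=3d+6,\qquad k=2^{d+1}d^2K,\qquad Q=n^{d/2},\qquad \rho(t)=1+\min(|t|,Q/|t|).
$$
The function $g(\theta)=1-\cos\theta=2\sin^2(\theta/2)$ satisfies
\begin{equation}\label{g}
g\Big(\sum_{b=1}^B\theta_b\Big)\le B\sum_{b=1}^Bg(\theta_b),\qquad g(\theta)\le\frac{\theta^2}2,\qquad g(\theta)\ge\frac{\theta^2}5\ \text{ if }|\theta|\le\pi .
\end{equation}

A \emph{Hoeffding sum} of order at most $d$ in a finite family of independent variables is a sum $V=\sum_{|J|\le d}V_J$, where $V_J$ is a function of the variables indexed by $J$ and has mean zero in each of them. For $q\ge2$ we have
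\begin{equation}\label{MZ}
\|V\|_q\le C_{d,q}\tn{V}_q,\qquad\text{where}\quad \tn{V}_q:=\Big(\sum_J\|V_J\|_q^2\Big)^{1/2}.
\end{equation}
This follows by induction on $d$, on grouping the terms according to $\max J$ and applying the inequalities of Burkholder and Minkowski.

\medskip

Let $X_1,\dots,X_n$ be independent, with values in standard Borel spaces. We study Hoeffding sums $W=\sum_{1\le|J|\le d}W_J$ such that
\begin{equation}\label{M}
\|W_J\|_q\le Mn^{-|J|/2}\qquad\text{for all }J,
\end{equation}
for some integer $3\le q\le3d+3$.

Choose an orthonormal basis $\xi_i=(\xi_{i,a})_a$ of the centered square-integrable functions of $X_i$, and expand $W_J=\sum_{(a_i)}c_{J,(a_i)}\prod_{i\in J}\xi_{i,a_i}$. The same series defines $W_J(Z)$ in $L^2$ whenever $Z_1,\dots,Z_n$ are independent centered sequences with orthonormal coordinates. Let $G_1,\dots,G_n$ be independent standard Gaussian sequences, independent of the $X_i$. For $R\subset[n]$, the \emph{hybrid} $Z^R$ is given by $Z^R_i=\xi_i$ for $i\in R$ and $Z^R_i=G_i$ otherwise. We set
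$$
W^R=\sum_JW_J(Z^R),\qquad W^G=W^\emptyset .
$$
Thus $W^{[n]}=W$, while $W^G$ is a sum of multiple Wiener-It\^o integrals. We have
\begin{equation}\label{hyb}
\|W_J(Z^R)\|_q\le C_{d,q}\|W_J\|_q .
\end{equation}
Indeed, given $(X_i)_{i\in R}$, Gaussian hypercontractivity bounds the $L^q$ norm of $W_J(Z^R)$ by a multiple of its $L^2$ norm, which equals the conditional $L^2$ norm of $W_J$.

\medskip

The terms of order $d$ define a symmetric Hilbert-Schmidt $d$-linear form
$$
T(z^1,\dots,z^d)=\sum_{i_1,\dots,i_d\ \mathrm{distinct}}W_{\{i_1,\dots,i_d\}}(z^1_{i_1},\dots,z^d_{i_d}),
$$
in which $z^j_{i_j}$ is substituted for $\xi_{i_j}$. Its squared norm is $d!\sum_{|J|=d}\E[W_J^2]\le M^2$.

We identify a real array $A$ of format $k\times\dots\times k\times dk$ with a $d$-linear form, denote its Euclidean norm by $|A|$, and put
$$
\sigma(A)=\min\big\{|A(u_1,\dots,u_{d-1},\cdot)|\ :\ u_j\in\R^k,\ |u_j|=1\big\}.
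$$
The function $\sigma$ is $1$-Lipschitz. For $d=2$ it is the smallest singular value.

\begin{definition}
Let $A^G$ be the array of the above format with entries $T(G^{1,l_1},\dots,G^{d,l_d})$, where the $G^{j,l}$ are independent copies of $(G_1,\dots,G_n)$. The non-degeneracy index of $W$ is $\eta(W)=\E[\sigma(A^G)]$.
\end{definition}

Finally, we recall two inequalities of Esseen, see Feller (1971), Section XVI.3, and Petrov (1975), Chapters III and V. Let $V$ have characteristic function $\varphi$. Let $F$ have limits $0$ and $1$ at $\mp\infty$, and let $F'$ be the inverse Fourier transform of an integrable function $f$ with $f(t)=1+O(|t|)$. Then, for $H>0$,
\begin{align}
\sup_x|\P(V\le x)-F(x)|&\le\int_{-H}^H\frac{|\varphi(t)-f(t)|}{|t|}\,dt+\frac{C\|F'\|_\infty}H,\label{ess}\\
\sup_x\P(|V-x|\le1/H)&\le\frac CH\int_{-H}^H|\varphi(t)|\,dt.\label{ess2}
\end{align}

\section{Multiplicative inequality}\label{s3}

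Let $(E_j,\nu_j)$, $j=1,\dots,d$, be probability spaces, and let $\tau:E_1\times\dots\times E_d\to\R$ be measurable. A finite formal sum $Y=\sum_ac_a[v_a]$ of points acts on functions by $Y(f)=\sum_ac_af(v_a)$, and $\tau$ extends multilinearly to formal sums. In particular, once all other arguments are fixed, $\tau(Y_1,\dots,Y_d)$ has the form $Y_j(f)$.

Let $\Pi_j^m$ be the formal sum of a Poisson$(m)$ number of independent points of law $\nu_j$, with independent symmetric signs as coefficients. Then
\begin{equation}\label{poi}
\E\big[e^{i\Pi^m_j(f)}\big]=\exp\Big(-m\int g(f)\,d\nu_j\Big).
\end{equation}
Taking $\Pi_1^m,\dots,\Pi_d^m$ independent, we define
$$
\psi_m(\alpha)=\E\big[\exp\big(i\alpha\,\tau(\Pi_1^m,\dots,\Pi_d^m)\big)\big],\qquad\alpha\in\R .
$$

\begin{lemma}\label{mult}
The function $\psi_m$ takes values in $[0,1]$, is non-increasing in $m$, and satisfies
$$
\psi_m(\alpha)\,\psi_m(\alpha')\le\psi_{m/2}(\alpha-\alpha'),\qquad\alpha,\alpha'\in\R .
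$$
\end{lemma}

\begin{proof}
Conditioning on all arguments but one and using \eqref{poi}, we see that $\psi_m\ge0$, and that the expectation is non-increasing in each of the $d$ intensities separately. Since $\psi_m$ is real, we have
$$
\psi_m(\alpha)\psi_m(\alpha')=\E\big[\exp\big(i\alpha\tau(\Pi_1,\dots,\Pi_d)-i\alpha'\tau(\Pi_1',\dots,\Pi_d')\big)\big],
$$
where $\Pi_j,\Pi_j'$ are independent copies of $\Pi_j^m$. Given all pairs other than $(\Pi_j,\Pi_j')$, the phase has the form $\Pi_j(f)+\Pi_j'(f')$. By \eqref{poi} and \eqref{g}, the conditional expectation is
$$
\exp\Big(-m\int\big(g(f)+g(f')\big)d\nu_j\Big)\le\exp\Big(-\frac m2\int g(f+f')\,d\nu_j\Big).
$$
The right-hand side is the conditional expectation obtained when both $\Pi_j$ and $\Pi_j'$ are replaced by one and the same copy of $\Pi_j^{m/2}$. After this replacement has been made for $j=1,\dots,d$, the phase is $(\alpha-\alpha')\tau(\Pi_1^{m/2},\dots,\Pi_d^{m/2})$.
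\end{proof}

Next we compare $\psi_m$ with its analogue for a finite array $A$ of format $s_1\times\dots\times s_d$, namely
$$
\chi_m(\alpha;A)=\E\big[\exp\big(i\alpha A(N_1,\dots,N_d)\big)\big].
$$
Here the vectors $N_j\in\Z^{s_j}$ are independent, and have independent coordinates with characteristic function $e^{-mg(\theta)}$. As above, $\chi_m$ is non-negative and non-increasing in each of the $d$ intensities.

\begin{lemma}\label{reduce}
Let $y_{j,l}$, $j\le d$, $l\le s_j$, be independent, each $y_{j,l}$ being the formal sum of $B$ independent points of law $\nu_j$. Assume that the array $(\tau(y_{1,l_1},\dots,y_{d,l_d}))$ belongs to a Borel set $\mathcal G$ with probability at least $p>0$. Then there is a probability measure $\pi$ on $\mathcal G$ such that, for all $m$ and $\alpha$,
$$
\psi_m(\alpha)\le\int\chi_{cm}(\alpha;A)\,\pi(dA),\qquad\text{where}\quad c=\frac{p}{2^dB^2\max_js_j}.
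$$
\end{lemma}

\begin{proof}
Write $y_j=(y_{j,l})_l$, and let $p_j$ be the conditional probability, given $y_1,\dots,y_j$, that the array belongs to $\mathcal G$. If $p_{j-1}\ge2^{1-j}p$, then the event $\{p_j\ge2^{-j}p\}$ has conditional probability at least $2^{-j}p$. Sample $y_1,\dots,y_d$ successively, conditioning $y_j$ on this event, and denote by $\E_j^*$ the expectation at step $j$. The resulting array belongs to $\mathcal G$ almost surely. Let $\pi$ be its law.

For every $f$, \eqref{g} gives
$$
\int g(f)\,d\nu_j\ge\frac1{s_jB^2}\,\E\Big[\sum_lg(y_{j,l}(f))\Big]\ge c\,\E_j^*\Big[\sum_lg(y_{j,l}(f))\Big].
$$
Hence, by Jensen's inequality,
$$
\E\big[e^{i\Pi_j^m(f)}\big]\le\E_j^*\Big[\prod_le^{-cm\,g(y_{j,l}(f))}\Big]=\E_j^*\,\E\Big[\exp\Big(i\sum_lN_{j,l}\,y_{j,l}(f)\Big)\Big],
$$
where $N_j$ has intensity $cm$. We may therefore replace $\Pi_j^m$ by $\sum_lN_{j,l}y_{j,l}$ without decreasing the expectation. We do so for $j=1,\dots,d$ in turn, conditioning at step $j$ on $(y_i,N_i)_{i<j}$ and $(\Pi_i^m)_{i>j}$.
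\end{proof}

\begin{lemma}\label{array}
Let $A$ have format $k\times\dots\times k\times dk$, with $\sigma(A)\ge\delta_1>0$ and $|A|\le1/\delta_1$. Then
$$
\chi_m(\alpha;A)\le C_{d,\delta_1}\min\big(|\alpha|m^{d/2},1/|\alpha|\big)^{-2^dK},\qquad\alpha\neq0 .
$$
\end{lemma}

\begin{proof}
Put $\Lambda=\min(|\alpha|m^{d/2},1/|\alpha|)^{1/(2d^2)}$. We have to show that $\chi_m\le C\Lambda^{-k}$, and may assume that $\Lambda$ is large. The number $P=\Lambda|\alpha|^{-1/d}$ satisfies $\Lambda^{2d+1}\le P\le\sqrt m$. By monotonicity we may replace $m$ by $P^2$. Integrating over $N_d$ gives
$$
\chi_{P^2}(\alpha;A)=\E\Big[\exp\Big(-P^2\sum_lg(\alpha\Gamma_l)\Big)\Big],\qquad\Gamma:=A(N_1,\dots,N_{d-1},\cdot).
$$
Each coordinate of $N_j$ has atoms at most $C/P$ and $k$-th absolute moment at most $CP^k$. Hence, outside an event of probability $C\Lambda^{-k}$, we have $P/\Lambda\le|N_j|\le P\Lambda$ for all $j<d$. Since $|\alpha|P^d=\Lambda^d$, these inequalities imply
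$$
\frac{\delta_1\Lambda}P\le|\alpha\Gamma|\le\frac{\Lambda^{2d-1}}{\delta_1P}\le\pi .
$$
By \eqref{g}, we conclude that $\chi_{P^2}(\alpha;A)\le e^{-\delta_1^2\Lambda^2/5}+C\Lambda^{-k}$.
\end{proof}

The last lemma is a version of the integration argument of Bentkus and G\"otze (1997).

\begin{lemma}\label{integ}
Let $\varphi$ be a characteristic function such that $|\varphi(t)\varphi(t')|\le C_0\,\rho(t-t')^{-K}$ for all $t,t'$. Then, for $H\ge1$, $\theta>0$ and $0<\gamma\le1$,
$$
\int_{|t|\le HQ}\min(|\varphi(t)|,\theta)\,dt\le CH\theta^{1-4/K},\qquad
\int_{\sqrt Q\le|t|\le\gamma Q}\frac{|\varphi(t)|}{|t|}\,dt\le\frac{C\gamma^{K-5}}Q,
$$
where $C$ depends only on $C_0$ and $d$.
\end{lemma}

\begin{proof}
For $0<\lambda\le1$, put $D=(C_0/\lambda^2)^{1/K}\ge1$. Two points of $\{|\varphi|>\lambda\}$ are at distance less than $D$ or greater than $Q/D$. Every interval of length $Q/D$ therefore meets this set in measure at most $D$. Its measure inside $[-HQ,HQ]$ is thus at most $3HD^2=CH\lambda^{-4/K}$. Integration over $\lambda\in(0,\theta)$ gives the first bound.

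Taking $t'=0$, we have $|\varphi(t)|\le C_0u^K$ for $\sqrt Q\le|t|\le uQ$. By the first bound, the part of the second integral over $uQ/2\le|t|\le uQ$ is at most $Cu^{K-5}/Q$. It remains to sum over $u=\gamma,\gamma/2,\gamma/4,\dots$
\end{proof}

\section{Berry-Esseen bound}\label{s4}

In this section we assume \eqref{M} and $\eta(W)\ge\delta>0$. The constants depend only on $d$, $M$ and $\delta$, and we take $n\ge n_0(d,M,\delta)$.

Let $Z$ be a hybrid and let $S\subset[n]$, $|S|\le d+1$. We first consider random variables of the form
\begin{equation}\label{U}
U=\sum_{|J|=d,\ J\cap S=\emptyset}W_J(Z)+U',
\end{equation}
where $U'$ is a finite sum of measurable terms, each involving at most $d-1$ of the $Z_i$, $i\notin S$. These terms may depend arbitrarily on $(Z_i)_{i\in S}$ and on auxiliary independent variables. Put $L=d(3d+3)+1$.

\begin{prop}\label{cf}
There are disjoint sets $I_1,\dots,I_L\subset[n]\setminus S$ and deterministic functions $\Psi_a:\R\to[0,1]$ with $\Psi_a(0)=1$, such that
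$$
\big|\E_{I_a}\big[e^{itU}\big]\big|\le\Psi_a(t),\qquad\Psi_a(t)\Psi_a(t')\le C\rho(t-t')^{-K}.
$$
Here $\E_I$ denotes integration over $(Z_i)_{i\in I}$ with all other variables fixed. If $Z_i$ is Gaussian for every $i\notin S$, then also $|\E_{I_a}[e^{itU}]|\le C(1+|t|)^{-K}$ for all $t$.
\end{prop}

\begin{proof}
$(i)$ \emph{Sampling a non-degenerate array.} Let $\nu$ be the law of $v=(i,z^0,z^1)$, where $i$ is uniform on $[n]$ and $z^0,z^1$ are independent copies of $Z_i$. Define
$$
\tau(v_1,\dots,v_d)=Q\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}W_{\{i_1,\dots,i_d\}}(z_1^{\omega_1},\dots,z_d^{\omega_d})
$$
if $i_1,\dots,i_d$ are distinct, and $\tau=0$ otherwise. By \eqref{M} and \eqref{hyb}, $\|\tau\|_3\le C$. Let $V(v)$ be the family equal to $\sqrt{n/2}\,(z^0-z^1)$ at the index $i$ and to zero at all other indices. It is centered with orthonormal coordinates, and $\tau(v_1,\dots,v_d)=2^{d/2}T(V(v_1),\dots,V(v_d))$.

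Form the array of Lemma~\ref{reduce}, with $\nu_j=\nu$ and format $k\times\dots\times k\times dk$, and denote it by $(2B)^{d/2}A_B$. The entries of $A_B$ are the values of $T$ at normalized sums of $B$ independent copies of $V$. Replace these $O(B)$ copies one at a time by standard Gaussian families, which turns $A_B$ into a copy of $A^G$. At each step the array is affine in the family being replaced. Its linear part has $L^3$ norm $O(B^{-1/2})$, by \eqref{MZ} and the argument for \eqref{hyb}. The first two conditional moments are unchanged by the replacement. Taylor's formula therefore gives
$$
\E[\Phi(A_B)]-\E[\Phi(A^G)]=O(B^{-1/2})
$$
for any fixed $\Phi$ with bounded third derivatives.

Take for $\Phi$ a mollification of $\sigma$ with $|\Phi-\sigma|\le\delta/4$. We can then fix $B=B(d,M,\delta)$ so that $\E[\sigma(A_B)]\ge\delta/4$. Since $\sigma(A_B)\le|A_B|$ and $\E[|A_B|^2]\le C$, there are constants $p,\delta_1>0$ such that $(2B)^{d/2}A_B$ belongs with probability at least $p$ to
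$$
\mathcal G=\{A:\ \sigma(A)\ge\delta_1,\ |A|\le1/\delta_1\}.
$$

$(ii)$ \emph{Choosing the sets.} Choose uniformly at random disjoint subsets $I_{a,j}$, $a\le L$, $j\le d$, of $[n]\setminus S$, each of size $m=\lfloor(n-|S|)/(Ld)\rfloor$. Let $\nu_{a,j}$ be $\nu$ conditioned on $i\in I_{a,j}$. Let $p_a$ be the probability that the array sampled from $\nu_{a,1},\dots,\nu_{a,d}$ belongs to $\mathcal G$.

Sampling these $L$ arrays independently involves a bounded number of indices. After averaging over the sets, the joint law of these indices is within $O(1/n)$ in total variation of that of independent uniform elements of $[n]$. Hence $\E[p_1\cdots p_L]\ge p^L-O(1/n)$. We can thus fix the sets so that $p_a\ge p^L/2$ for every $a$.

Put $I_a=\bigcup_jI_{a,j}$, and let $\psi^a$ be the function of Section~\ref{s3} associated with $\tau$ and $\nu_{a,1},\dots,\nu_{a,d}$. Lemmas~\ref{reduce} and \ref{array} give
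\begin{equation}\label{single}
\psi^a_{m'}(\alpha)\le C\min\big(|\alpha|(m')^{d/2},1/|\alpha|\big)^{-2^dK}\qquad\text{for all }m'>0 .
\end{equation}

$(iii)$ \emph{Symmetrization.} Apply the Cauchy-Schwarz inequality successively in the $d$ groups of variables indexed by $I_{a,1},\dots,I_{a,d}$. This replaces $U$ by its $d$-fold alternating difference, in which every term that misses one of the groups cancels. Therefore
$$
\big|\E_{I_a}\big[e^{itU}\big]\big|^{2^d}\le\E\big[\exp\big(i(t/Q)\tau(Y_1,\dots,Y_d)\big)\big],\qquad Y_j:=\sum_{i\in I_{a,j}}[(i,Z_i,Z_i')],
$$
where $Z'$ is an independent copy of $Z$. Given the other arguments, the phase is $Y_j(f)$ with $f(i,z^0,z^1)=u_i(z^0)-u_i(z^1)$ for some functions $u_i$. Consequently
$$
\E\big[e^{iY_j(f)}\big]=\prod_{l\in I_{a,j}}\big|\E\big[e^{iu_l(Z_l)}\big]\big|^2=\prod_{l\in I_{a,j}}\big(1-\E[g(f(l,Z_l,Z_l'))]\big)\le\exp\Big(-m\int g(f)\,d\nu_{a,j}\Big).
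$$
By \eqref{poi}, we may replace each $Y_j$ in turn by $\Pi_j^m$. The first assertion follows with $\Psi_a(t)=\psi^a_m(t/Q)^{1/2^d}$, by Lemma~\ref{mult} and \eqref{single}.

In the Gaussian case the $u_i$ are linear. By \eqref{g}, for every $b>0$,
$$
\E\big[e^{iY_j(f)}\big]=\exp\Big(-\frac m2\int f^2d\nu_{a,j}\Big)\le\exp\Big(-mb^2\int g(f/b)\,d\nu_{a,j}\Big).
$$
We may thus replace $Y_j$ by $b^{-1}\Pi_j^{mb^2}$, which gives the bound $\psi^a_{mb^2}(t/(Qb^d))$. Apply \eqref{single} and let $b\to\infty$.
\end{proof}

\begin{lemma}\label{weights}
Let $U$ be as in \eqref{U}. Let $V_1,\dots,V_s$, $0\le s\le q$, be Hoeffding sums of order at most $d$ in the $Z_i$ and the auxiliary variables. Then
$$
\big|\E\big[V_1\cdots V_s\,e^{itU}\big]\big|\le C\rho(t)^{-K}\prod_{b=1}^s\tn{V_b}_q .
$$
If $Z_i$ is Gaussian for every $i\notin S$, then $\rho(t)$ can be replaced by $1+|t|$.
\end{lemma}

\begin{proof}
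Split each $V_b$ into a bounded number of pieces, according to which of $I_1,\dots,I_L$ are met by the index set of a component. Each piece involves at most $d$ of these sets, and by \eqref{MZ} its $L^q$ norm is at most $C\tn{V_b}_q$. Since $sd<L$, a product of $s$ pieces does not depend on the variables of some $I_a$. Integrate first over these variables, using Proposition~\ref{cf} with $t'=0$, and then apply H\"older's inequality.
\end{proof}

For disjoint $S,R_0\subset[n]$, define
$$
\Delta_{S,R_0}(t)=\sum_{R\subset S}(-1)^{|S\setminus R|}\,\E\big[e^{itW^{R\cup R_0}}\big].
$$
M\"obius inversion gives $\E[e^{itW}]=\sum_S\Delta_{S,\emptyset}(t)$. Grouping the sets of size at least $\ell$ according to their $\ell$ smallest elements, we obtain Bergstr\"om's identity
\begin{equation}\label{berg}
\E\big[e^{itW}\big]=\sum_{|S|<\ell}\Delta_{S,\emptyset}(t)+\sum_{|S|=\ell}\Delta_{S,\{i\,:\,i>\max S\}}(t),\qquad\ell\ge1 .
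\end{equation}

\begin{lemma}\label{diff}
If $1\le|S|=r\le q/3$, then
$$
|\Delta_{S,R_0}(t)|\le Cn^{-3r/2}\,|t|\,(1+|t|)^{-4}
$$
for $|t|\le\sqrt Q$. If $R_0=\emptyset$, this holds for all $t$.
\end{lemma}

\begin{proof}
For $u\in[0,1]^S$, let $U_R(u)$ be obtained from $W^{R\cup R_0}$ by multiplying its $i$-th argument by $u_i$, $i\in S$. The function $D(u)=\sum_{R\subset S}(-1)^{|S\setminus R|}\E[e^{itU_R(u)}]$ is of class $C^q$. As $\xi_i$ and $G_i$ have the same first two moments, $D$, $\partial_iD$ and $\partial_i^2D$ vanish on $\{u_i=0\}$. Taylor's formula in each variable gives
$$
|\Delta_{S,R_0}(t)|=|D(1,\dots,1)|\le\sup_u\Big|\Big(\prod_{i\in S}\partial_i^3\Big)D(u)\Big| .
$$
Up to signs, this derivative is a sum of a bounded number of terms
$$
(it)^s\,\E\big[\partial^{\gamma_1}U_R\cdots\partial^{\gamma_s}U_R\;e^{itU_R}\big],\qquad1\le s\le3r,
$$
where the $\gamma_b$ are non-zero multi-indices with $\sum_b|\gamma_b|=3r$. By \eqref{M} and \eqref{hyb}, we have $\tn{\partial^\gamma U_R}_q\le Cn^{-|\gamma|/2}$. Since $U_R(u)$ has the form \eqref{U} and $3r-1-K\le-4$, Lemma~\ref{weights} gives the result.
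\end{proof}

We can now state the general bound. The terms of the expansion are
$$
\mathcal E_r(x)=\sum_{|S|=r}\ \sum_{R\subset S}(-1)^{|S\setminus R|}\,\P(W^R\le x),\qquad r\ge0 .
$$
Thus $\mathcal E_0$ is the distribution function of $W^G$, and $\mathcal E_r$ only involves hybrids in which all but at most $r$ variables are Gaussian.

\begin{theorem}\label{main}
Let $1\le\ell\le d$. Assume \eqref{M} with $q=3\ell$, and $\eta(W)\ge\delta>0$. There are $C$ and $n_0$, depending only on $d$, $M$ and $\delta$, such that for $n\ge n_0$,
\begin{equation}\label{mainbd}
\sup_{x\in\R}\Big|\P(W\le x)-\sum_{r=0}^{\ell-1}\mathcal E_r(x)\Big|\le Cn^{-\ell/2}.
\end{equation}
For $r<\ell$, the function $\mathcal E_r$ is of class $C^1$, with $\|\mathcal E_r\|_\infty+\|\mathcal E_r'\|_\infty\le Cn^{-r/2}$. In addition,
\begin{equation}\label{conc}
\sup_{x\in\R}\P\big(|W-x|\le n^{-d/2}\big)\le Cn^{-d/2}.
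\end{equation}
\end{theorem}

\begin{proof}
The Fourier-Stieltjes transform of $\mathcal E_r$ is $e_r=\sum_{|S|=r}\Delta_{S,\emptyset}$. Proposition~\ref{cf} and Lemma~\ref{diff} give, for all $t$,
$$
|e_0(t)|\le C(1+|t|)^{-K},\qquad|e_r(t)|\le Cn^{-r/2}|t|(1+|t|)^{-4},\quad1\le r<\ell .
$$
The assertions on $\mathcal E_r$ follow by Fourier inversion.

Let $\varphi(t)=\E[e^{itW}]$ and $f=\sum_{r<\ell}e_r$. By \eqref{berg} and Lemma~\ref{diff},
$$
\int_{|t|\le\sqrt Q}\frac{|\varphi(t)-f(t)|}{|t|}\,dt\le Cn^{-\ell/2},\qquad\int_{|t|>\sqrt Q}\frac{|f(t)|}{|t|}\,dt\le CQ^{-3/2}.
$$
By Proposition~\ref{cf}, Lemma~\ref{integ} applies to $\varphi$, so that
$$
\int_{\sqrt Q\le|t|\le Q}\frac{|\varphi(t)|}{|t|}\,dt\le\frac CQ,\qquad\int_{|t|\le Q}|\varphi(t)|\,dt\le C .
$$
Now \eqref{mainbd} and \eqref{conc} follow from \eqref{ess} and \eqref{ess2} with $H=Q$.
\end{proof}

\section{Non-degeneracy criteria}\label{s5}

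The \emph{partition rank} of a $d$-linear form on a finite-dimensional space is the least number of products $a((x_j)_{j\in I})\,b((x_j)_{j\notin I})$, with $a,b$ multilinear and $\emptyset\ne I\subsetneq[d]$, needed to write it as a sum. The set $I$ may vary from one product to another. A kernel $h\in L^2(\mu^{\otimes d})$ defines the form
$$
h[f_1,\dots,f_d]=\int h\cdot(f_1\otimes\dots\otimes f_d)\,d\mu^{\otimes d}
$$
on $L^2(\mu)$. We denote by $\rk(h)$ the supremum of the partition ranks of its restrictions to finite-dimensional subspaces.

We use the following theorem of Cohen and Moshkovitz (2023), whose counterpart for polynomials is due to Schmidt (1985). \emph{The partition rank of a complex $d$-linear form $A$ on finite-dimensional spaces is at most $C_d$ times the codimension of the variety $\{(x_1,\dots,x_{d-1}):A(x_1,\dots,x_{d-1},\cdot)=0\}$, where $C_d$ depends only on $d$.} We put $r_d=2C_d\,dk$.

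\begin{prop}\label{rank}
Let $W_n$ be given by \eqref{Wn}, with square-integrable symmetric degenerate kernels. If $\rk(h_d)\ge r_d$, then $\eta(W_n)$ converges to a positive limit.
\end{prop}

\begin{proof}
Write $h=h_d$. Let $A^h$ be the array with entries $h[\Gamma^{1,l_1},\dots,\Gamma^{d,l_d}]$, where the $\Gamma^{j,l}$ are independent isonormal processes on $L^2(\mu)$. If we add to the definition of $T$ the tuples $(i_1,\dots,i_d)$ with repetitions, then $A^G$ changes by $O(n^{-1/2})$ in $L^2$ and becomes a copy of $A^h$. Hence $\eta(W_n)\to\E[\sigma(A^h)]$.

Choose a finite-dimensional subspace $V$ on which $h$ has partition rank at least $r_d$. The real part of a complex product is a sum of two real products, so the complex partition rank is at least $r_d/2$. By the theorem above, the real algebraic set
$$
\mathcal Z=\{x\in V^{d-1}:\ h[x,\cdot]=0\text{ on }V\}
$$
has codimension at least $dk$.

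For fixed unit vectors $u_1,\dots,u_{d-1}\in\R^k$, the tuples of linear maps $M_j:\R^k\to V$ with $(M_ju_j)_{j<d}\in\mathcal Z$ form a set of codimension at least $dk$. The vectors $u_j$ range over a manifold of dimension $(d-1)(k-1)<dk$. The union of these sets is therefore a semialgebraic set of positive codimension, and we choose $M_1,\dots,M_{d-1}$ outside it. Next, for fixed $u_j$, the linear maps $M_d:\R^{dk}\to V$ with $h[M_1u_1,\dots,M_{d-1}u_{d-1},M_d\,\cdot]=0$ form a subspace of codimension $dk$. By the same dimension count we can choose $M_d$ so that $A_0=h[M_1\cdot,\dots,M_d\,\cdot]$ satisfies $\sigma(A_0)>0$.

Shift each $\Gamma^{j,l}$ by $\lambda M_je_l$, where $(e_l)$ is the canonical basis. The shifted array, divided by $\lambda^d$, converges in probability to $A_0$ as $\lambda\to\infty$. By the Cameron-Martin theorem, these shifts preserve null sets. Hence $\P(\sigma(A^h)>0)>0$.
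\end{proof}

The next criterion covers the setting of de Jong's theorem.

\begin{prop}\label{dejong}
There are $\varepsilon_d,\delta_d>0$ with the following property. Let $W=\sum_{|J|=d}W_J$ satisfy \eqref{M} with $q=4$, $\E[W^2]=1$ and $|\E[W^4]-3|\le\varepsilon_d$. Then $\eta(W)\ge\delta_d$ for $n\ge n_0(d,M)$.
\end{prop}

\begin{proof}
Replace the variables one at a time by Gaussian ones. At each step the part containing the replaced variable has $L^4$ norm $O(n^{-1/2})$, and only its third and fourth powers contribute to the change of the fourth moment. Hence $|\E[W^4]-\E[(W^G)^4]|\le Cn^{-1/2}$. It thus suffices to show that $\liminf\eta(W)>0$ along any sequence with $\E[(W^G)^4]\to3$.

By Nualart and Peccati (2005), the contractions $T\otimes_rT$, $1\le r<d$, tend to zero along such a sequence. The entries of $A^G$ are orthogonal elements of the $d$-th Wiener chaos with variance $d!$. The self-contractions of their kernels are linear combinations of copies of $T\otimes_rT$. By Peccati and Tudor (2005), $A^G$ converges in law to an array $A$ of independent $N(0,d!)$ entries. For fixed unit vectors $u_j$, the condition $A(u_1,\dots,u_{d-1},\cdot)=0$ has codimension $dk$, so the preceding dimension count gives $\sigma(A)>0$ almost surely. We conclude by Fatou's lemma.
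\end{proof}

\begin{prop}\label{eig}
Let $d=2$, and let $|\lambda_1|\ge|\lambda_2|\ge\cdots$ be the eigenvalues of $T$. Then $\eta(W)\ge c\big(\sum_{j\ge k}\lambda_j^2\big)^{1/2}$ for an absolute constant $c>0$.
\end{prop}

\begin{proof}
The matrix $A^G$ has the law of $\Sigma^{1/2}\Gamma$, where $\Sigma=\sum_j\lambda_j^2\gamma_j\gamma_j^\top$, and where $\gamma_j\in\R^k$ and $\Gamma\in\R^{k\times2k}$ are independent and standard Gaussian. Grouping the indices into consecutive blocks of length $k$, we bound the smallest eigenvalue of $\Sigma$ from below by $\sum_{b\ge1}\lambda_{bk}^2\omega_b$, where the $\omega_b$ are i.i.d.\ and positive. By convexity of the Euclidean norm,
$$
\eta(W)\ge\E[\sigma(\Gamma)]\;\E[\sqrt{\omega_1}]\,\Big(\sum_{b\geq 1}\lambda_{bk}^2\Big)^{1/2}.
$$
Finally, $k\sum_b\lambda_{bk}^2\ge\sum_{j\ge k}\lambda_j^2$.
\end{proof}

\section{Applications to $U$-statistics}\label{s6}

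\subsection{Symmetric statistics}

Let $X_1,X_2,\dots$ be i.i.d.\ with law $\mu$, and let $W_n$ be given by \eqref{Wn}, where each $h_j$ is symmetric and has mean zero in each argument. By Dynkin and Mandelbaum (1983), $W_n$ converges in law to $W_\infty=\sum_jI_j(h_j)/j!$, where $I_j$ denotes the multiple Wiener-It\^o integral over $L^2(\mu)$. Let $F_0$ and $f_0$ be the distribution function and the characteristic function of $W_\infty$. In this subsection and the next, constants may depend on $\mu$ and on the kernels.

\begin{theorem}\label{sym}
Let $1\le\ell\le d$. Assume that $h_1,\dots,h_d\in L^{3\ell}$ and $\rk(h_d)\ge r_d$. There are $C^1$ functions $F_j$, bounded together with their derivatives and independent of $n$, such that
$$
\sup_{x\in\R}\Big|\P(W_n\le x)-\sum_{j=0}^{\ell-1}n^{-j/2}F_j(x)\Big|=O(n^{-\ell/2}).
$$
\end{theorem}

\begin{proof}
For later use we allow $1\le\ell\le d+1$ in steps $(i)$--$(iii)$, with $q=3\ell$. We show that $\varphi_n(t)=\E[e^{itW_n}]$ satisfies
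\begin{equation}\label{exp}
\Big|\varphi_n(t)-\sum_{j=0}^{\ell-1}n^{-j/2}f_j(t)\Big|\le Cn^{-\ell/2}|t|(1+|t|)^{-4},\qquad|t|\le\sqrt Q,
\end{equation}
where $|f_0(t)|\le C(1+|t|)^{-K}$ and $|f_j(t)|\le C|t|(1+|t|)^{-4}$, $j\ge1$, for all $t$.

For a finite vector $w$ of weights, put
$$
U(w)=\sum_{1\le|J|\le d}\Big(\prod_{i\in J}w_i\Big)h_{|J|}(X_J).
$$
Suppose that a large number $n'$ of the weights have a common value $w_*>0$ with $n'w_*^2\in[1/3,1]$. Regard the other variables as auxiliary. Then $(n'w_*^2)^{-d/2}U(w)$ has the form \eqref{U} for the statistic $W_{n'}$. By Proposition~\ref{rank}, Lemma~\ref{weights} therefore applies to $U(w)$, with $n'$ in place of $n$ in the definition of $\rho$.

\smallskip
$(i)$ Let $\varepsilon=n^{-1/2}$ and $B\ge1$. For $R\subset[n]$, let $w^R$ consist of $n$ slots. Slot $i$ holds one weight $\varepsilon$ if $i\in R$, and $B$ weights $\varepsilon/\sqrt B$ otherwise. Define $\Delta_{S,R_0}$ with $U(w^R)$ in place of $W^R$. Identity \eqref{berg} still holds, with left-hand side $\varphi_n(t)$.

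The bound of Lemma~\ref{diff} for $|t|\le\sqrt Q$ also holds, uniformly in $B$. Indeed, multiply the weights of slot $i\in S$ by $u_i$. Then $U$ is a polynomial in $u_i$. Given the other slots, the coefficients of $u_i$ and $u_i^2$ have mean zero, and the second moment of the first is the same for both kinds of slot. This gives the required vanishing on $\{u_i=0\}$. Moreover $\tn{\partial^\gamma U}_q\le C\varepsilon^{|\gamma|}$, because the squared weights of each slot add up to $\varepsilon^2$. Finally, at least $n/3$ slots outside $S$ are of the same kind, so Lemma~\ref{weights} applies with $n'\ge n/3$.

\smallskip
$(ii)$ Let $0\le j\le d$, and let $\varepsilon$ now range over $[0,(2d)^{-1/2}]$. Take $j$ weights equal to $\varepsilon$ and $n'$ weights equal to $\sqrt{(1-j\varepsilon^2)/n'}$. By the Dynkin-Mandelbaum theorem, applied conditionally on $X_1,\dots,X_j$, the expectation $\E[e^{itU(w)}]$ converges as $n'\to\infty$ to
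$$
\beta_j(\varepsilon,t)=\E\Bigg[\exp\Bigg(it\sum_{a=1}^d\ \sum_{J\subset[j],\,|J|\le a}\varepsilon^{|J|}(1-j\varepsilon^2)^{(a-|J|)/2}\,\frac{I_{a-|J|}(h_a(X_J,\cdot))}{(a-|J|)!}\Bigg)\Bigg].
$$
This function is of class $C^q$ in $\varepsilon$, and $\beta_0=f_0$. Before passing to the limit we have $\tn{\partial_\varepsilon^sU(w)}_q\le C$, so Lemma~\ref{weights} bounds the derivatives of $\E[e^{itU(w)}]$. These bounds pass to the limit through finite differences. We obtain $|f_0(t)|\le C(1+|t|)^{-K}$ and
\begin{equation}\label{beta}
|\partial_\varepsilon^s\beta_j(\varepsilon,t)|\le C|t|(1+|t|)^{-4},\qquad1\le s\le q,\quad t\in\R .
\end{equation}

\smallskip
$(iii)$ Put $c_r=\sum_{j=0}^r(-1)^{r-j}\binom rj\beta_j$. Letting $B\to\infty$ in step $(i)$ yields
$$
\Big|\varphi_n(t)-f_0(t)-\sum_{r=1}^{\ell-1}\binom nrc_r(n^{-1/2},t)\Big|\le Cn^{-\ell/2}|t|(1+|t|)^{-4},\qquad|t|\le\sqrt Q .
$$
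It also yields $c_r(n^{-1/2},t)=O(n^{-3r/2})$ for fixed $t$. Hence the Taylor coefficients of $c_r(\cdot,t)$ at $0$ vanish below the order $3r$. Expand $c_r$ with a remainder of order $2r+\ell\le q$, using \eqref{beta}, and multiply by
$$
\binom nr=\frac{\varepsilon^{-2r}}{r!}\prod_{i<r}(1-i\varepsilon^2),\qquad\varepsilon=n^{-1/2}.
$$
Collecting the powers of $\varepsilon$ gives \eqref{exp}.

\smallskip
$(iv)$ For $j\ge1$, define $F_j(x)=-\frac1{2\pi}\int e^{-itx}f_j(t)\frac{dt}{it}$. These functions vanish at infinity and have bounded continuous derivatives. We conclude from \eqref{exp}, Lemma~\ref{integ} and \eqref{ess}, as in the proof of Theorem~\ref{main}.
\end{proof}

\subsubsection*{Optimality}

Let $h_j=0$ for $j<d$, and let $h_d$ be integer-valued. Then $n^{d/2}W_n$ is an integer with variance $O(n^d)$. By Chebyshev's inequality, $W_n$ has an atom of mass at least $cn^{-d/2}$. No continuous function can therefore approximate its distribution function within $o(n^{-d/2})$. An example is $h_d(x_1,\dots,x_d)=\sum_{a=1}^s\prod_jx_{j,a}$, with $\mu$ uniform on $\{-1,1\}^s$. Its rank is at least $s/2$, see the proof of Corollary~\ref{forms}.

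A rank assumption is also necessary. Let $a(X_1)$ take the values $1$, $-1$, $0$ with probabilities $1/4$, $1/4$, $1/2$. Let $b$ be any symmetric degenerate kernel of order $d-1$ supported in $\{a=0\}^{d-1}$. Then $\big(\sum_ia(X_i)\big)\big(\sum_Jb(X_J)\big)$ is a degenerate $U$-statistic of order $d$, and it vanishes with probability at least $cn^{-1/2}$.

\subsection{Non-lattice kernels}

We call $h_d$ \emph{non-lattice} if there is no $a>0$ such that
$$
\tilde h:=\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}h_d(X_1^{\omega_1},\dots,X_d^{\omega_d})
$$
belongs to $a\Z$ almost surely, where the $X_j^0,X_j^1$ are independent with law $\mu$.

\begin{lemma}\label{weyl}
Let $\psi_m$ be associated with $\tau=\tilde h$ and $\nu_j=\mu\otimes\mu$. If $h_d$ is non-lattice, then $\psi_m\to0$ uniformly on compact subsets of $\R\setminus\{0\}$ as $m\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{mult} and Dini's theorem, it suffices to treat a fixed $\alpha\ne0$. For every integer $b_0$, the set $\mathcal G=\{A\in\R:b_0!\,\alpha A\notin2\pi\Z\}$ contains $\tilde h$ with positive probability. Apply Lemma~\ref{reduce} with $B=s_j=1$. For $A\in\mathcal G$, the number $\theta=\alpha A/(2\pi)$ is either irrational or has denominator $b>b_0$.

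By monotonicity, we may fix the intensity of $N_1,\dots,N_{d-1}$ at $m_0$ while that of $N_d$ tends to infinity. This gives
$$
\lim_{m\to\infty}\chi_m(\alpha;A)\le\P(\theta N_1\cdots N_{d-1}\in\Z).
$$
Now let $m_0\to\infty$. If $\theta$ is irrational, the right-hand side tends to zero. Otherwise the event forces $\gcd(N_j,b)\ge b^{1/(d-1)}$ for some $j$. Since the $N_j$ become uniform modulo $b$, the limit is at most $(d-1)\,\mathrm{d}(b)\,b^{-1/(d-1)}$, where $\mathrm d(b)=b^{o(1)}$ is the number of divisors of $b$. We conclude by dominated convergence and by letting $b_0\to\infty$.
\end{proof}

\begin{theorem}\label{nonlattice}
Let $h_d\in L^3$ be symmetric, degenerate and non-lattice, with $\rk(h_d)\ge r_d$.
\beg{enumerate}
\item[a)] Let $S_n=\sum_{J\subset[n],|J|=d}h_d(X_J)+R_n$, where $R_n$ is any sum of functions of fewer than $d$ of the $X_i$. If $n^{-d/2}S_n$ converges in law, then the limit has a continuous density $p$, and for every $a>0$,
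$$
\sup_{y\in\R}\big|n^{d/2}\,\P(y\le S_n\le y+a)-a\,p(n^{-d/2}y)\big|\longrightarrow0 .
$$
\item[b)] If $h_1,\dots,h_d\in L^{3d+3}$, then
$$
\sup_{x\in\R}\Big|\P(W_n\le x)-\sum_{j=0}^{d}n^{-j/2}F_j(x)\Big|=o(n^{-d/2}).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\varphi_n$ be the characteristic function of $S_n/Q$ in case a), and of $W_n$ in case b). By Propositions~\ref{cf} and \ref{rank}, it satisfies the assumption of Lemma~\ref{integ}. Step $(iii)$ in the proof of Proposition~\ref{cf} also gives $|\varphi_n(t)|^{2^d}\le\psi_m(t/Q)$, with $\psi_m$ as in Lemma~\ref{weyl} and $m\ge cn$. Therefore
\begin{equation}\label{small}
\sup_{\gamma Q\le|t|\le HQ}|\varphi_n(t)|\longrightarrow0,\qquad0<\gamma<1\le H .
\end{equation}

a) The limit $\varphi$ of $\varphi_n$ satisfies $|\varphi(t)|\le C(1+|t|)^{-K}$, so $p$ exists and is bounded and continuous. By \eqref{small} and the bound $|\varphi_n|\le C\rho^{-K}$, we have $|\varphi_n(t)|\le C\gamma^K$ on $1/\gamma\le|t|\le HQ$ for large $n$. By Lemma~\ref{integ}, the integral of $|\varphi_n|$ over this range is at most $CH\gamma^{K-4}$. As $\gamma$ is arbitrary,
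$$
\int_{|t|\le HQ}|\varphi_n(t)-\varphi(t)|\,dt\longrightarrow0\qquad\text{for every }H .
$$
By Fourier inversion, $Q\,\E[u(S_n-y)]-p(y/Q)\int u\to0$ uniformly in $y$, for every continuous integrable $u$ with compactly supported Fourier transform. The indicator of $[0,a]$ lies between two such functions whose integrals are arbitrarily close to $a$, which proves a).

b) Use \eqref{exp} with $\ell=d+1$, and \eqref{ess} on $[-HQ,HQ]$. The range $|t|\le\sqrt Q$ contributes $o(1/Q)$, as do the $f_j$ outside this range. By Lemma~\ref{integ}, the integral of $|\varphi_n(t)/t|$ over $\sqrt Q\le|t|\le\gamma Q$ is at most $C\gamma^{K-5}/Q$. Over $\gamma Q\le|t|\le HQ$ it is $o(1/Q)$, by the same lemma and \eqref{small}. The upper limit of $Q$ times the error is thus at most $C(\gamma^{K-5}+1/H)$, which is arbitrarily small.
\end{proof}

\subsection{Weighted $U$-statistics}

Let $X_1,\dots,X_n$ be independent, real, centered and of unit variance, and let
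$$
W=\sum_{|J|=d}a_J\prod_{i\in J}X_i,\qquad\sum_Ja_J^2=1,\qquad|a_J|\le Mn^{-d/2}.
$$
Here $W^G$ is the same polynomial in independent standard normal variables.

\begin{corollary}\label{weighted}
\beg{enumerate}
\item[a)] Let $1\le\ell\le d$. Assume that $\|X_i\|_{\ell+2}\le M$, that the first $\ell+1$ moments of each $X_i$ are those of $\mathcal N$, and that $\eta(W)\ge\delta$. Then $d_K(W,W^G)\le C_{d,M,\delta}\,n^{-\ell/2}$.
\item[b)] Assume only that $\|X_i\|_4\le M$ and $\E[X_i^3]=0$. Then
$$
d_K(W,\mathcal N)\le C_{d,M}\Big(\big|\E[W^3]\big|+\big|\E[W^4]-3\big|+\frac1n\Big).
$$
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $n$ is large. For a), take $S=\{i\}$ and $q=\ell+2$ in the proof of Lemma~\ref{diff}. The function $D$ now vanishes at $0$ together with its first $\ell+1$ derivatives. Bounding the next derivative by Lemma~\ref{weights}, we get
$$
|\Delta_{\{i\},R_0}(t)|\le Cn^{-(\ell+2)/2}|t|(1+|t|)^{-4},\qquad|t|\le\sqrt Q .
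$$
Sum over $i$ in the first-order case of \eqref{berg}, and conclude as in Theorem~\ref{main}.

For b), we may assume that $|\E[W^4]-3|\le\varepsilon_d$. Proposition~\ref{dejong} and a) give $d_K(W,W^G)\le C/n$. Replacing one variable at a time shows that $\E[W^3]=\E[(W^G)^3]$ and $|\E[W^4]-\E[(W^G)^4]|\le C/n$. Finally, by Nourdin and Peccati (2015), every unit variance element $F$ of the $d$-th Wiener chaos satisfies
$$
d_K(F,\mathcal N)\le C\max\big(|\E[F^3]|,\E[F^4]-3\big).
$$
Their theorem is stated along sequences converging to $\mathcal N$. Applying it to a sequence along which the ratio of the two sides would tend to infinity shows that $C$ can be taken to depend only on $d$.
\end{proof}

\section{Quadratic and higher degree forms}\label{s7}

\subsubsection*{Quadratic forms}

Let $X_1,\dots,X_n$ be independent, centered and of unit variance, let $A=(a_{ij})$ be symmetric, and let
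$$
Q_n=\sum_{i\ne j}a_{ij}X_iX_j+\sum_ia_{ii}(X_i^2-1),\qquad|a_{ij}|\le\frac Mn\ \ (i\ne j),\qquad|a_{ii}|\le\frac M{\sqrt n}.
$$
Denote by $|\lambda_1|\ge|\lambda_2|\ge\cdots$ the eigenvalues of the off-diagonal part of $A$. The condition in a) below allows every individual eigenvalue to tend to zero, so it covers Gaussian and non-Gaussian limits together. For other expansions in the Gaussian case, see G\"otze et al.\ (2007).

\begin{corollary}\label{quad}
\begin{enumerate}
\item[a)] If $\|X_i\|_{12}\le M$ and $\sum_{j\ge k}\lambda_j^2\ge\delta$, then
$$
\sup_x|\P(Q_n\le x)-\mathcal E_0(x)-\mathcal E_1(x)|\le C_{M,\delta}/n .
$$
\item[b)] If $a_{ii}=0$, $\E[Q_n^2]=1$, $\|X_i\|_4\le M$ and $\E[X_i^3]=0$, then
$$
d_K(Q_n,\mathcal N)\le C_M\big(|\Tr(A^3)|+\Tr(A^4)\big).
$$
\end{enumerate}
\end{corollary}

\begin{proof}
Part a) follows from Theorem~\ref{main} and Proposition~\ref{eig}. In b), the third and fourth cumulants of the Gaussian counterpart are $8\Tr(A^3)$ and $48\Tr(A^4)$, and they differ from those of $Q_n$ by $O(1/n)$. Since $\Tr(A^4)\ge(\Tr(A^2))^2/n=1/(4n)$, the claim follows from Corollary~\ref{weighted}.
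\end{proof}

For a normalized symmetric conference matrix we have $\Tr(A^3)=0$ and $\Tr(A^4)=1/(4n)$. The bound in b) is then $O(1/n)$, and this order is exact for Rademacher variables because of the atoms.

\subsubsection*{Values of forms at integer points}

Call a real form \emph{non-singular} if its gradient has no non-zero complex zero, and \emph{irrational} if it is not a real multiple of a form with integer coefficients. For quadratic forms, the two conclusions below are the Oppenheim conjecture, proved by Margulis (1989), and the Davenport-Lewis conjecture, proved in at least nine variables by Bentkus and G\"otze (1999b). Rydin Myerson (2016) treated Diophantine inequalities of higher degree in far fewer variables than we need, under a genericity condition on the coefficients when $d\ge4$. No such condition is required here.

\begin{corollary}\label{forms}
Let $f$ be a real polynomial of degree $d\ge2$ in $s\ge2r_d$ variables, whose leading form $f_d$ is non-singular and irrational. If $f_d$ is indefinite, then $f(\Z^s)$ is dense in $\R$. If $f_d$ is positive definite, then the gaps between consecutive elements of $f(\Z^s)$ tend to zero.
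\end{corollary}

\begin{proof}
Let the $X_i$ be uniform on $\{-1,0,1\}^s$, and let $h_d$ be the symmetric $d$-linear form with $h_d(x,\dots,x)=d!\,f_d(x)$. Then $S_n=f(X_1+\dots+X_n)$ has the form considered in Theorem~\ref{nonlattice}~a). Moreover, $n^{-d/2}S_n$ converges in law to $f_d(\Gamma)$, where $\Gamma$ is a non-degenerate centered Gaussian vector.

Every coefficient of $h_d$ is taken by $\tilde h$ with positive probability, so $h_d$ is non-lattice. If $h_d$ has partition rank $r$, then $f_d=\sum_{j\le r}u_jv_j$ for some forms $u_j,v_j$ of positive degree. If $2r<s$, these forms have a common non-zero complex zero, at which the gradient of $f_d$ vanishes. Hence $\rk(h_d)\ge s/2\ge r_d$, and Theorem~\ref{nonlattice}~a) applies.

If $f_d$ is indefinite, it has a real zero at which its gradient does not vanish. Then $\P(|f_d(\Gamma)|\le u)\ge cu$ for small $u$, so $p(0)>0$. Every fixed interval therefore contains $S_n$ with positive probability for large $n$.

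If $f_d$ is positive definite, choose $x_0>0$ with $p(x_0)>0$. As $y\to\infty$, choose $n=n(y)$ so that $n^{-d/2}y\to x_0$. For every $a>0$, the interval $[y,y+a]$ then contains a value of $f$ for all large $y$.
\end{proof}

\section*{References}
\footnotesize
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item V. Bentkus and F. G\"otze (1997). Uniform rates of convergence in the CLT for quadratic forms in multidimensional spaces. \emph{Probab. Theory Related Fields} 109, 367--416.
\item V. Bentkus and F. G\"otze (1999a). Optimal bounds in non-Gaussian limit theorems for $U$-statistics. \emph{Ann. Probab.} 27, 454--521.
\item V. Bentkus and F. G\"otze (1999b). Lattice point problems and distribution of values of quadratic forms. \emph{Ann. of Math.} 150, 977--1027.
\item H. Bergstr\"om (1951). On asymptotic expansions of probability functions. \emph{Skand. Aktuarietidskr.} 34.
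\item A. Cohen and G. Moshkovitz (2023). Partition and analytic rank are equivalent over large fields. \emph{Duke Math. J.} 172.
\item P. de Jong (1990). A central limit theorem for generalized multilinear forms. \emph{J. Multivariate Anal.} 34, 275--289.
\item C. D\"obler (2024). The Berry-Esseen bound in de Jong's CLT. \emph{Statist. Probab. Lett.} 215.
\item C. D\"obler and G. Peccati (2017). Quantitative de Jong theorems in any dimension. \emph{Electron. J. Probab.} 22.
\item E.B. Dynkin and A. Mandelbaum (1983). Symmetric statistics, Poisson point processes, and multiple Wiener integrals. \emph{Ann. Statist.} 11, 739--745.
\item C.-G. Esseen (1945). Fourier analysis of distribution functions. \emph{Acta Math.} 77, 1--125.
\item W. Feller (1971). \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed. Wiley.
\item F. G\"otze (1979). Asymptotic expansions for bivariate von Mises functionals. \emph{Z. Wahrsch. Verw. Gebiete} 50, 333--355.
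\item F. G\"otze (1985). Asymptotic expansions in functional limit theorems. \emph{J. Multivariate Anal.} 16, 1--20.
\item F. G\"otze, A. Tikhomirov and V. Yurchenko (2007). Asymptotic expansion in the central limit theorem for quadratic forms. \emph{J. Math. Sci.} 147.
\item F. G\"otze and A.Yu. Zaitsev (2014). Explicit rates of approximation in the CLT for quadratic forms. \emph{Ann. Probab.} 42, 354--397.
\item A. Grebennikov (2026). Optimal bound for the polynomial Littlewood-Offord problem. arXiv:2610.08708.
\item K.H. Huang, M. Austern and P. Orbanz (2024). Gaussian universality for approximately polynomial functions of high-dimensional data. arXiv:2403.10711.
\item Z. Jin, M. Kwan, L. Sauermann and Y. Wang (2025). Algebraic aspects of the polynomial Littlewood-Offord problem. Preprint.
\item M. Kwan, A. Sah, L. Sauermann and M. Sawhney (2023). Anticoncentration in Ramsey graphs and a proof of the Erd\H{o}s-McKay conjecture. \emph{Forum Math. Pi} 11.
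\item S. Lovett (2019). The analytic rank of tensors and its applications. \emph{Discrete Anal.}, Paper 7.
\item G.A. Margulis (1989). Discrete subgroups and ergodic theory. In \emph{Number Theory, Trace Formulas and Discrete Groups}, 377--398. Academic Press.
\item E. Mossel, R. O'Donnell and K. Oleszkiewicz (2010). Noise stability of functions with low influences: invariance and optimality. \emph{Ann. of Math.} 171, 295--341.
\item I. Nourdin and G. Peccati (2015). The optimal fourth moment theorem. \emph{Proc. Amer. Math. Soc.} 143, 3123--3133.
\item D. Nualart and G. Peccati (2005). Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.} 33, 177--193.
\item G. Peccati and C.A. Tudor (2005). Gaussian limits for vector-valued multiple stochastic integrals. \emph{S\'eminaire de Probabilit\'es XXXVIII}, 247--262.
\item V.V. Petrov (1975). \emph{Sums of Independent Random Variables}. Springer.
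\item N. Privault and G. Serafin (2020). Berry-Esseen bounds for functionals of independent random variables. arXiv preprint, October 2020.
\item S.L. Rydin Myerson (2016). \emph{Systems of Forms in Many Variables}. DPhil thesis, University of Oxford.
\item S.L. Rydin Myerson (2018). Quadratic forms and systems of forms in many variables. \emph{Invent. Math.} 213, 205--235.
\item W.M. Schmidt (1985). The density of integer points on homogeneous varieties. \emph{Acta Math.} 154, 243--296.
\item C. Stone (1965). A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36, 546--551.
\end{list}

\end{document}
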